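\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\partial}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\SF}{\mathcal{S}}
\newcommand{\half}{{\textstyle\frac12}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}
\title{Uniqueness of steady water waves with arbitrary vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove uniqueness theorems for steady gravity water waves of finite depth and arbitrary amplitude. The flows are two-dimensional, have no surface tension, and may carry any distribution of vorticity. For given mass flux and vorticity function, there is at most one unidirectional solitary wave with a prescribed fluid speed at the crest, and at most one Stokes wave with prescribed speeds at the crest and the trough. These speeds are real-analytic coordinates on the sets of all such waves. In particular, solitary waves undergo no secondary bifurcation, and translation is their only steady neutral mode except at critical points of the Bernoulli constant. When the vorticity is nonnegative we determine exactly which speeds occur. For constant vorticity we also obtain uniqueness for solitary waves that may overhang and have critical layers.
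\end{abstract}

\section{Introduction}

Russell's experiments \cite{Russell} suggested that the solitary waves on a given channel form a family with a single parameter: once the height of a wave is known, so are its speed and its shape. The mathematical theory has since shown that many steady waves exist. Irrotational periodic and solitary waves of large amplitude were found by Keady and Norbury \cite{KN78} and by Amick and Toland \cite{AT81a,AT81b}. Large waves with vorticity were constructed by Constantin and Strauss \cite{CS04}, Wheeler \cite{W13}, and Kozlov and Lokharu \cite{KL23}, among others. These constructions rest on degree theory or analytic continuation. They produce connected sets of solutions, but they do not tell whether those sets branch, or whether other waves lie outside them.

The question matters for stability. Pego and Sun \cite{PS} proved that small irrotational solitary waves are asymptotically stable for the linearized Euler equations, modulo two neutral modes. Those modes come from translating the wave and from moving it along its family, so the result depends on knowing that the family is a smooth curve which accounts for all the degeneracy at zero frequency. For large waves this information has been missing. Lin's instability theorem for steep solitary waves \cite{Lin}, for example, takes the absence of secondary bifurcation as a hypothesis.

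Uniqueness is known for waves close to the critical stream; see \cite{KKL17} for general vorticity. For irrotational periodic waves on deep water, Kobayashi gave computer-assisted proofs for a bounded range of Nekrasov's parameter and for the extreme wave \cite{Ko04,Ko10}. In the other direction, Plotnikov \cite{Pl92} showed that the linearized problem degenerates infinitely often along the irrotational solitary branch, and that the Froude number does not determine the wave. Kozlov \cite{K23,K24} obtained related results with vorticity. He proved that the first degeneracy occurs at a simple eigenvalue, and left open whether it is a turning point or a secondary bifurcation. The survey \cite{Survey} asks whether any set of parameters determines a solitary wave, and whether every solitary wave is a limit of periodic ones.

Here we show that the fluid speed at the crest determines a unidirectional solitary wave. There is no restriction on the amplitude, or on the sign, size or shape of the vorticity function. A periodic wave with one crest per period is determined likewise by the speeds at its crest and trough. The same parameters are nondegenerate, and this rules out secondary bifurcation of solitary waves. For nonnegative vorticity we identify the range of the parameters, and find that every solitary wave is a limit of periodic waves. The method also applies to the solitary waves with constant vorticity studied by Haziot and Wheeler \cite{HW23}, which need not be graphs or unidirectional. (That solitary waves with constant vorticity can overhang was proved in \cite{DPMW}.) The results are stated in section~\ref{S.main}.

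The proofs concern the nodal domains of the difference of two waves. If the crest speeds agree, this difference takes both signs near the crest. A nodal domain that is shut in near the crest must reach the free surface, by the maximum principle. It must also reach the vertical line under the crest, since otherwise one wave could be slid horizontally until it touched the other. Hence it encloses a nodal domain of the opposite sign, and the process never ends. An energy estimate shows that there is no room for infinitely many such domains.

Several ingredients are familiar. The sliding method and the use of small sets in the maximum principle go back to Berestycki and Nirenberg \cite{BN91}. Planar nodal arguments have long been used for the sloshing problem \cite{KKM04}. The closest idea we know is in the work of Frank, Lenzmann and Silvestre on fractional ground states \cite{FL13,FLS16}, where it is shown that an even solution of a linear nonlocal equation cannot vanish at the origin. Their proof of that fact needs a monotone potential. Ours uses only the monotonicity of the waves themselves, and this is what allows arbitrary vorticity.

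We do not settle the dynamical stability of large waves. Nor do we treat extreme waves, with a stagnation point at the crest, or periodic waves with several crests per period.

\section{Equations of motion and variations}

{\bf Basic equations.}
We work in a frame moving with the wave, in units for which gravity and the mass flux equal $1$. The velocity is $(u,v)=(\psi_y,-\psi_x)$. We put the origin of $y$ at the level of the total head, so that the bed is $y=-R$, where $R$ is the Bernoulli constant. The steady Euler equations become
\begin{equation}\label{e.psi}
\begin{aligned}
\Delta\psi+\omega(\psi)&=0 &&\text{for } -R<y<\eta(x),\\
\psi=1,\quad \half|\nabla\psi|^2+y&=0 &&\text{on } y=\eta(x),\\
\psi&=0 &&\text{on } y=-R .
\end{aligned}
\end{equation}
The vorticity function $\omega\in C^{1,\alpha}[0,1]$, with $0<\alpha<1$, is fixed but arbitrary. We write $\Omega(p)=\int_0^p\omega$. The constant $R$ is one of the unknowns.

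Except in Theorem~\ref{t.over} and its proof, the flow is unidirectional, $u>0$. The streamline $\psi=p$ is then a graph $y=h(x,p)$, with $u=1/h_p$ and $v=h_x/h_p$. Put $f(a,b)=(1+a^2)/2b$. In the strip $\Sigma=\R\times[0,1]$, problem \eqref{e.psi} takes the form of Dubreil-Jacotin (see \cite{CS04,KLW}):
\begin{equation}\label{e.h}
\nabla\cdot f'(\nabla h)=\omega(p) \ \text{ in }\Sigma,\qquad
f_b(\nabla h)=h \ \text{ on } p=1,\qquad
h=-R \ \text{ on } p=0.
\end{equation}
The Hessian
\[
f''(a,b)=\begin{pmatrix} 1/b & -a/b^2\\ -a/b^2 & (1+a^2)/b^3\end{pmatrix}
\]
is positive definite for $b>0$. By a {\it solution} we mean a function $h$ with finite norm in $C^{2,\alpha}(\Sigma)$ and $\inf h_p>0$ that satisfies \eqref{e.h} for some $R$. By Schauder theory it belongs to $C^{3,\alpha}(\Sigma)$. The flow force
\[
\SF=\int_0^1\Bigl(\frac{1-h_x^2}{2h_p^2}-h-\Omega(p)+\Omega(1)\Bigr)h_p\,dp
\]
of a solution is independent of $x$.

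\medskip
{\bf Streams.}
The solutions that do not depend on $x$ are
\[
H(p;s)=-\frac{s^2}2-\int_p^1\bigl(s^2+2\Omega(1)-2\Omega(t)\bigr)^{-1/2}dt,
\qquad s>s_0:=\sqrt{2(\max\Omega-\Omega(1))},
\]
where $s$ is the surface speed. The integral $\int_0^1H_p^3\,dp$ decreases from $\infty$ to $0$ as $s$ increases, so it equals $1$ at a unique critical speed $s_*$. Streams with $s>s_*$ are called supercritical. They are strictly ordered, because
\begin{equation}\label{e.order}
\D_sH(p;s)=-s\Bigl(1-\int_p^1H_p^3\,dt\Bigr)<0
\qquad\text{for } s>s_*,\ 0\le p\le1.
\end{equation}
The Bernoulli constant $\RR(s)=-H(0;s)$ decreases for $s<s_*$ and increases for $s>s_*$. The depth $\delta(s)=\int_0^1H_p\,dp$ decreases, and $\SF=\half\delta^2+\int_0^1H_p^{-1}dp$ satisfies $d\SF/ds=\delta\, d\RR/ds$. Integrating $d\SF=\delta\,d\RR$ from $s_*$ in both directions, we recover the classical fact that
\begin{equation}\label{e.conj}
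\text{two streams with the same } R \text{ and the same } \SF \text{ coincide.}
\end{equation}

{\bf Waves.}
A {\it solitary wave} is a solution that is not a stream but converges to a stream $H(\cdot\,;s)$ as $x\to+\infty$. We use the following theorem of Kozlov, Lokharu and Wheeler \cite{KLW}, which builds on the symmetry theorem of Craig and Sternberg \cite{CrSt} and its extensions.

\begin{theorem}[\cite{KLW}]\label{t.klw}
Every solitary wave has $s>s_*$. After a translation it is even in $x$, with $h_x<0$ for $x>0$ and $0<p\le1$.
\end{theorem}

We always make this translation. A {\it Stokes wave} of half-period $L$ is an even, $2L$-periodic solution with $h_x<0$ for $0<x<L$ and $0<p\le1$. The speeds at the crest and the trough are
\[
q_c=\sqrt{-2h(0,1)},\qquad q_t=\sqrt{-2h(L,1)} .
\]
For a solitary wave we set $L=\infty$ and $q_t=s$. In both cases $0<q_c<q_t$.

\medskip
{\bf Variations.}
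A function $d\in C^2(\Sigma)$, not necessarily bounded, will be called a {\it variation} if
\begin{equation}\label{e.var}
\nabla\cdot(A\nabla d)=0\ \text{ in }\Sigma,\qquad
(A\nabla d)\cdot e_2=d\ \text{ on } p=1,\qquad
d \text{ is constant on } p=0,
\end{equation}
for some symmetric, uniformly positive definite matrix $A$ of class $C^1$. There are two examples.
\begin{itemize}
\item The difference $d=h-\tilde h$ of two solutions is a variation, with $A=\int_0^1f''(\nabla\tilde h+t\nabla d)\,dt$.
\item With $A=f''(\nabla h)$, \eqref{e.var} is the linearization of \eqref{e.h} about $h$, with $R$ allowed to vary. We call its solutions {\it infinitesimal variations} of $h$. One of them is $h_x$.
\end{itemize}
Our choice of origin for $y$ is what makes the surface condition homogeneous when the Bernoulli constants differ.

Variations have the unique continuation property \cite{HW53}: one that vanishes on an open set, or has zero Cauchy data on a segment, vanishes identically. We also use the maximum principle in the following form.
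\begin{quote}
(MP) If a variation is nonnegative near a point $z\in\Sigma$ with $p>0$, and $d(z)=0$, then $d\equiv0$.
\end{quote}
For $p<1$ this follows from the strong maximum principle and unique continuation. For $p=1$ we have $d_x(z)=0$, so the surface condition gives $d_p(z)=0$, and Hopf's lemma applies.

\section{Main results}\label{S.main}

{\bf Uniqueness.}
In the first theorem, the Bernoulli constant, the period and the upstream state are not prescribed.

\begin{theorem}\label{t.main}
(Uniqueness) For every vorticity function $\omega$ the following hold.
\begin{itemize}
\item[(i)] Two solitary waves with the same crest speed coincide.
\item[(ii)] Two Stokes waves with the same crest speed and the same trough speed coincide.
\end{itemize}
\end{theorem}

{\bf The families of waves.}
Let $I$ be the set of crest speeds of solitary waves. For $q\in I$ let $h^q$ be the corresponding wave, and $\sigma(q)$ its upstream surface speed. Let $\UU$ be the set of pairs $(q_c,q_t)$ that belong to Stokes waves.

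\begin{theorem}\label{t.smooth}
(Nondegeneracy) For every vorticity function $\omega$ the following hold.
\begin{itemize}
\item[(i)] $I$ is an open subset of $(0,s_*)$, and $q\mapsto(\sigma(q),h^q)\in\R\times C^{2,\alpha}(\Sigma)$ is real analytic. If $q$ tends to an endpoint of a component of $I$, other than $s_*$, then $\inf u\to0$.
\item[(ii)] $\UU$ is open, and $L$, $R$ and $h(L\,\cdot\,,\cdot)\in C^{2,\alpha}(\Sigma)$ are real-analytic functions on $\UU$.
\item[(iii)] The infinitesimal variations of $h^q$ that vanish on the bed and tend to zero as $|x|\to\infty$ are spanned by $h^q_x$ if $dR/dq\ne0$, and by $h^q_x$ and $\D_qh^q$ if $dR/dq=0$.
\end{itemize}
\end{theorem}

So the solitary waves lie on disjoint analytic arcs, with no branch points and no loops. The steady linearized problem degenerates exactly at critical points of $R$, and each such degeneracy is simple. When $\omega=0$, $R$ is an increasing function of the Froude number, so the degenerate waves found by Plotnikov are critical points of the wave speed. For periodic waves, the continua of \cite{CS04} lie in level sets of $L$ on the surface $\UU$. By Sard's theorem they are free of branch points for almost every period.

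\medskip
{\bf Classification.}
When $\omega\ge0$, so that the speed of a stream is least at its surface, we can list all the waves.

\begin{theorem}\label{t.class}
(Classification) Suppose $\omega\ge0$. Then $I=(0,s_*)$, $\sigma(q)\to s_*$ as $q\to s_*$, and
\[
\UU=\{(q_c,q_t):\ 0<q_c<s_*,\ \ q_c<q_t<\sigma(q_c)\}.
\]
As $q_t\uparrow\sigma(q_c)$ with $q_c$ fixed, $L\to\infty$ and the Stokes waves converge to $h^{q_c}$ in $C^2_{\rm loc}(\Sigma)$.
\end{theorem}

Thus there is exactly one solitary wave for each crest speed below the critical speed, and there are no others.

\medskip
{\bf Overhanging waves.}
Now let $\omega$ be constant, and drop the assumption that $u>0$. Here we fix the Bernoulli constant and leave the flux free. We put the bed at $y=0$, so that the total head is at $y=R$, and we use the stream function $\varphi=\psi|_{\rm surface}-\psi$.

A {\it monotone solitary wave} has upstream depth $\delta$ and crest height $b$, with $0<\delta<b<R$, and fluid domain
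\[
G=\{0<y\le\delta\}\cup\{\delta<y<b,\ |x|<X(y)\}.
\]
The function $X$ is positive on $(\delta,b)$, tends to $0$ at $b$, and tends to $\infty$ at $\delta$. It need not be monotone, so the wave may overhang. The free surface $S$ is a $C^{2,\alpha}$ curve. The function $\varphi\in C^2(\bar G)$ is even in $x$, is constant on the bed, and satisfies
\[
\Delta\varphi=\omega \ \text{ in }G,\qquad
\varphi=0,\ \ |\nabla\varphi|^2=2(R-y)\ \text{ on }S,\qquad
\varphi_x<0\ \text{ in } G\cap\{x>0\}.
\]
Extended by zero above $S$, it converges uniformly as $|x|\to\infty$ to a supercritical stream:
\begin{equation}\label{e.up}
\varphi\to\varphi^\infty(y)=s(\delta-y)_++\frac\omega2(\delta-y)_+^2,
\qquad s=\sqrt{2(R-\delta)},\qquad s(s+\omega\delta)>\delta .
\end{equation}
Stagnation points and closed streamlines inside the fluid are allowed.

\begin{theorem}\label{t.over}
(Uniqueness with overhang) Two monotone solitary waves with the same constant vorticity, the same Bernoulli constant and the same crest height coincide.
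\end{theorem}

\section{Nodal domains near a crest}

Fix $\ell>0$ and let $\Pi=[0,\ell]\times[0,1]$. We refer to its edges as the left side, the right side, the top and the bed. A {\it nodal domain} of $d$ is a component of $\{d>0\}\cap\Pi$ or of $\{d<0\}\cap\Pi$. It is relatively open in $\Pi$ and may contain boundary points. An {\it island} is a nodal domain that meets neither side and whose closure does not meet the bed.

With $A$ as in \eqref{e.var}, let
\[
\QQ(\phi)=\int_\Pi A\nabla\phi\cdot\nabla\phi\,dx\,dp-\int_0^\ell\phi(x,1)^2\,dx .
\]

\begin{lemma}\label{l.small}
There is $c>0$, depending only on $\ell$ and the ellipticity constant of $A$, with the following property. If $\phi\not\equiv0$ is Lipschitz, vanishes on the bed and satisfies $\QQ(\phi)=0$, then $E=\{x:\phi(x,1)\ne0\}$ has measure at least $c$.
\end{lemma}

\pf By the trace inequality and H\"older's inequality,
\[
\int_\Pi A\nabla\phi\cdot\nabla\phi=\|\phi(\cdot,1)\|_{L^2}^2
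\le|E|^{1/2}\|\phi(\cdot,1)\|_{L^4}^2
\le K|E|^{1/2}\int_\Pi A\nabla\phi\cdot\nabla\phi ,
\]
and the last integral is not zero.
\done

\subsection{Absence of islands}

\begin{lemma}\label{l.island}
Let $h$ and $\tilde h$ be solutions with $h_x<0$ and $\tilde h_x<0$ in $(0,\ell)\times(0,1]$. Then $h-\tilde h$ has no island. Neither has any infinitesimal variation of $h$.
\end{lemma}

\pf 1. Suppose $D$ is an island of $h-\tilde h$. Exchanging the two solutions if necessary, we may assume $h>\tilde h$ in $D$. Given $(x,p)\in D$, let $x'\ge0$ be the left endpoint of the maximal horizontal segment in $D$ through this point. Since $D$ misses the left side, $h=\tilde h$ at $(x',p)$. Therefore
\[
\tilde h(x,p)<h(x,p)<h(x',p)=\tilde h(x',p),
\]
and there is a unique $r=r(x,p)\in(0,x-x')$ with $\tilde h(x-r,p)=h(x,p)$. Set $r=0$ on $\bar D\setminus D$, where $h=\tilde h$. Then $r$ is the only solution of that equation in $[0,x]$ at every point of the compact set $\bar D$, so it is continuous there.

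Let $r$ attain its maximum $r_*>0$ at $z=(x,p)\in D$. Near $z$ the variation $\tilde h(\cdot-r_*,\cdot)-h$ is nonnegative, and it vanishes at $z$. By (MP) it vanishes identically. Evaluating it at $(x'+r_*,p)$ gives $h(x'+r_*,p)=\tilde h(x',p)=h(x',p)$. As $0\le x'<x'+r_*<x$, this contradicts the monotonicity of $h$.

2. Let $A=f''(\nabla h)$. For smooth $\phi$ with compact support in $(0,\ell)\times(0,1]$, test the equation for $h_x$ against $\phi^2/h_x$. This gives
\begin{equation}\label{e.hardy}
\QQ(\phi)=\int_\Pi h_x^2\,A\nabla(\phi/h_x)\cdot\nabla(\phi/h_x)\ge0 .
\end{equation}
By density, $\QQ\ge0$ on the space of $H^1$ functions that vanish on the sides and the bed. Suppose an infinitesimal variation $w$ has an island $D$, and let $\phi$ equal $w$ in $D$ and $0$ elsewhere. Then $\phi$ belongs to that space, and testing \eqref{e.var} against $\phi$ gives $\QQ(\phi)=0$. So $\phi$ is a minimizer, and $\nabla\cdot(A\nabla\phi)=0$ inside $\Pi$. It has one sign and vanishes near the bed, so $\phi\equiv0$ by the strong maximum principle. This is a contradiction.
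\done

\subsection{Absence of caps}

We say that a variation $d$ is {\it pinned on the left} if it has no island in $\Pi$ and
\[
d \text{ is even about } x=0,\qquad A_{12}(0,\cdot)=0,\qquad d(0,1)=0 .
\]
It is {\it pinned on the right} if the same conditions hold with $x=\ell$ in place of $x=0$. The condition on $A_{12}$ holds in both of our examples when the underlying solutions are even about the line in question. The next proposition is the main step in all that follows. Its mirror image holds for variations pinned on the right.

\begin{prop}\label{p.cap}
Let $d\not\equiv0$ be pinned on the left.
\begin{itemize}
\item[(a)] $d$ takes both signs in every neighborhood of $(0,1)$ in $\Pi$. It does not vanish identically on the left side, or on the top.
\item[(b)] For $\epsilon\ge0$, every component of $\{\pm d>\epsilon\}\cap\Pi$ that misses the right side meets the top.
\item[(c)] No nodal domain meets both the left side and the top.
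\item[(d)] There is a neighborhood of the top such that every nodal domain that meets it also meets the right side.
\end{itemize}
\end{prop}

\pf 1. The first claim in (a) follows from (MP) and evenness. If $d$ vanished on the left side or on the top, its Cauchy data would vanish there, and $d$ would be zero.

2. Let $D$ be a component of $\{d>\epsilon\}\cap\Pi$ that misses the right side. It misses the bed as well, since $d$ is constant on the bed. Let $\phi$ equal $d-\epsilon$ in $D$ and $0$ elsewhere. The conormal derivative of $d$ vanishes on the left side, so testing \eqref{e.var} against $\phi$ gives
\[
0<\int_\Pi A\nabla\phi\cdot\nabla\phi=\int_0^\ell d(x,1)\,\phi(x,1)\,dx .
\]
The same applies to $-d$, and this proves (b). When $\epsilon=0$ the identity says that $\QQ(\phi)=0$. By Lemma~\ref{l.small},
\begin{equation}\label{e.fat}
\text{a nodal domain that misses the right side meets the top in a set of measure}\ \ge c.
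\end{equation}

3. Suppose a nodal domain $D_0$ meets the left side and the top. Being relatively open, it contains a simple polygonal arc $\Gamma_0$ that joins these two edges, avoids the corners, and otherwise lies in the interior of $\Pi$. Let $C_0$ be the component of $\Pi\setminus\Gamma_0$ that contains $(0,1)$. Its closure meets neither the bed nor the right side.

By (a), $C_0$ contains a point where $d$ has the sign opposite to its sign in $D_0$. The nodal domain $D_1$ of this point cannot meet $\Gamma_0$, so $D_1\subset C_0$. It meets the top by (b). It meets the left side because it is not an island. Hence $D_1$ contains an arc $\Gamma_1$ of the same kind as $\Gamma_0$, which cuts off a region $C_1\subset C_0$.

Continuing, we obtain nodal domains $D_j\supset\Gamma_j$ with $D_{j+1}\subset C_j\subset C_{j-1}$. For $k>j$ the domain $D_k$ lies in $C_j$, which does not meet $\Gamma_j$. So the $D_j$ are distinct, and hence disjoint. Each $D_j$ with $j\ge1$ misses the right side, and by \eqref{e.fat} it occupies a part of the top of measure at least $c$. This is impossible, and (c) follows.

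4. By (a), some nodal domain $D_*$ meets the left side. By (c) it misses the top, so by (b) it meets the right side. It therefore contains a simple arc that joins the two sides and avoids the top and the bed. The part of $\Pi$ above this arc is a neighborhood of the top. Any other nodal domain that meets this neighborhood is contained in it, and so stays away from the bed. Since it is not an island, it meets a side. If it meets the left side, then (c) and (b) show that it meets the right side too. This proves (d).
\done

\section{Uniqueness and nondegeneracy}

\subsection{Two vanishing theorems}

\begin{prop}\label{p.sol}
Let $d$ be a variation that is pinned on the left for every $\ell>0$. Suppose that $d(x,\cdot)$ converges uniformly as $x\to\infty$ to a function $d_\infty$, which is either identically zero or nowhere zero on $[0,1]$. Then $d\equiv0$.
\end{prop}

\pf Suppose $d\not\equiv0$. If $d_\infty$ has no zero, choose $\ell$ so that $d$ has one strict sign on the right side. By parts (a) and (d) of Proposition~\ref{p.cap}, nodal domains of both signs meet the right side. This is a contradiction.

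If $d_\infty\equiv0$, take a point on the left side where $|d|=2\epsilon>0$, and choose $\ell$ so that $|d|<\epsilon$ on the right side. By (b), the component of $\{|d|>\epsilon\}$ that contains this point meets the top. This contradicts (c).
\done

\begin{prop}\label{p.per}
Let $d_0$ be pinned on the left and $d_1$ pinned on the right, possibly with different matrices $A$. If $d_0\le d_1$ in $\Pi$, then $d_0\equiv0$ or $d_1\equiv0$.
\end{prop}

\pf Suppose neither vanishes identically. By parts (a) and (d) of Proposition~\ref{p.cap}, $d_0$ has a nodal domain $D$ that meets the top and the right side. If $d_0>0$ in $D$, then $D$ lies in a nodal domain of $d_1$, which contradicts the mirror image of (c). So $d_0<0$ in $D$.

The set $D$ contains an arc $\Gamma$ from the top to the right side, which separates the corner $(\ell,1)$ from the left side. By the mirror images of (a) and (d), $d_1$ has a negative nodal domain $D'$ that meets the left side and also meets the region cut off by $\Gamma$. So $D'$ meets $\Gamma$. Since $d_0\le d_1<0$ in $D'$, we have $D'\subset D$. Thus $D$ meets the left side and the top, contrary to (c).
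\done

\subsection{Proof of Theorem~\ref{t.main}}

Let $h$ and $\tilde h$ be solitary waves with the same crest speed, and with upstream speeds $s$ and $\tilde s$. By Theorem~\ref{t.klw} and Lemma~\ref{l.island}, $d=h-\tilde h$ is pinned on the left for every $\ell$. Its limit is $H(\cdot\,;s)-H(\cdot\,;\tilde s)$, and $s,\tilde s>s_*$. By \eqref{e.order} this limit is identically zero or nowhere zero. Proposition~\ref{p.sol} gives $h=\tilde h$.

Now let $h$ and $\tilde h$ be Stokes waves with the same $q_c$ and $q_t$, and with half-periods $L\le\tilde L$. Take $\ell=L$ and put
\[
d_0=h-\tilde h,\qquad d_1=h-\tilde h(\cdot+\tilde L-L,\cdot).
\]
The first difference aligns the crests, and the second aligns the troughs. The solution $\tilde h$ and its translate both decrease on $(0,L)$, so Lemma~\ref{l.island} applies to both differences. Thus $d_0$ is pinned on the left and $d_1$ is pinned on the right. The monotonicity of $\tilde h$ also gives $d_0\le d_1$ in $\Pi$. By Proposition~\ref{p.per}, $h$ is a translate of $\tilde h$. Hence $L=\tilde L$ and $h=\tilde h$.
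\done

\subsection{Proof of Theorem~\ref{t.smooth}}

The statement about the endpoints of $I$ is proved in section~\ref{S.lim}. We prove the rest here.

1. Suppose a solitary wave has $q_c\ge s_*$. The variation $H(\cdot\,;q_c)-h$ is nonnegative on $p=1$. Since $q_t>q_c\ge s_*$, \eqref{e.order} shows that it is positive on the bed and at infinity. By the maximum principle it is nonnegative in $\Sigma$. It vanishes at the crest, which contradicts (MP). Hence $I\subset(0,s_*)$.

2. Write $h=H(\cdot\,;s)+g$. Here $g$ ranges over the even functions in $C^{2,\alpha}(\Sigma)$ that vanish on the bed and tend to zero at infinity, together with their derivatives up to order two. The first two equations of \eqref{e.h} define a real-analytic map of $(g,s)$ into the corresponding subspace of $C^\alpha(\Sigma)\times C^{1,\alpha}(\R)$. At a solitary wave, its derivative with respect to $g$ is Fredholm of index zero. This is a standard consequence of the Schauder estimates and the invertibility of the limiting operator at a supercritical stream; see \cite{W13}.

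We append the equation $h(0,1)=-q^2/2$. The derivative of the enlarged system with respect to $(g,s)$ again has index zero. An element $(\dot g,\dot s)$ of its kernel gives an even infinitesimal variation $w=\dot g+\dot s\,\D_sH$, with $w(0,1)=0$ and with limit $\dot s\,\D_sH$. By Lemma~\ref{l.island}, \eqref{e.order} and Proposition~\ref{p.sol}, $w\equiv0$. So $\dot s=0$ and $\dot g=0$.

The implicit function theorem now gives a local analytic family of solitary waves, parametrized by $q$. They are even, so their crests are at $x=0$ by Theorem~\ref{t.klw}. By Theorem~\ref{t.main} they are the waves $h^q$. Thus $I$ is open and $(\sigma(q),h^q)$ is analytic.

3. For a Stokes wave write $h(x,p)=k(x/L,p)$, with $k$ even and of period $2$. Regard \eqref{e.h}, together with
\[
k(0,1)=-q_c^2/2,\qquad k(1,1)=-q_t^2/2,
\]
as an analytic system for $(k,R,L)$. By Schauder theory on the period cell, its derivative is Fredholm of index zero. Let $(\dot k,\dot R,\dot L)$ lie in the kernel. Changing its sign if necessary, we may assume $\dot L\le0$. The functions
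\[
d_0=\dot k(x/L,p)-\frac{\dot L}{L}\,x\,h_x,\qquad
d_1=d_0+\dot L\,h_x=\dot k(x/L,p)-\frac{\dot L}{L}\,(x-L)\,h_x
\]
are infinitesimal variations of $h$. With $\ell=L$, Lemma~\ref{l.island} shows that $d_0$ is pinned on the left and $d_1$ is pinned on the right. Also $d_0\le d_1$ in $\Pi$. By Proposition~\ref{p.per} one of them vanishes. The other is then $\pm\dot Lh_x$, which is both even and odd about one side of $\Pi$. Hence $\dot L=0$, and then $\dot k=0$ and $\dot R=0$. The implicit function theorem applies.

It remains to check that a nearby even periodic solution $\tilde h$ is monotone. On its half-period, $\phi=\max(\tilde h_x,0)$ vanishes on the sides and the bed, and satisfies $\QQ(\phi)=0$ with $A=f''(\nabla\tilde h)$. Since $h_x<0$ on the open top, $\phi$ is nonzero only on a part of the top of small measure. Lemma~\ref{l.small} gives $\phi=0$, and (MP) gives $\tilde h_x<0$ for $p>0$ between the crest and the trough. In view of Theorem~\ref{t.main}, this proves (ii).

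4. Let $w$ be as in (iii). Its even and odd parts have the same properties, so we treat them separately.

The function $\D_qh^q$ is an even infinitesimal variation. It equals $-q\ne0$ at the crest, and it tends to $\sigma'(q)\D_sH$ at infinity. If $w$ is even, choose $\lambda$ so that $w-\lambda\D_qh^q$ vanishes at the crest. Proposition~\ref{p.sol} gives $w=\lambda\D_qh^q$. This function vanishes on the bed and at infinity exactly when $\lambda\sigma'(q)=0$. Since $R=\RR(\sigma(q))$ and $\RR'>0$ on $(s_*,\infty)$, the condition $\sigma'(q)=0$ is equivalent to $dR/dq=0$.

Suppose $w$ is odd. Because $\int_0^1H_p^3\,dp<1$, the Cauchy--Schwarz inequality shows that the contribution to $\QQ$ of each vertical section is coercive for large $x$. Testing \eqref{e.var} against $w$ and letting $\ell\to\infty$, we find that $w\in H^1(\Sigma)$ and that $\QQ(w)=0$ on the half-strip $x>0$. Inequality \eqref{e.hardy} holds on this half-strip, so $|w|$ minimizes $\QQ$ and solves the equation there. Hence $w$ either vanishes identically or has no zero in the open half-strip. Subtracting a multiple of $h^q_x$ to create a zero, we conclude that $w$ is a multiple of $h^q_x$.
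\done

\section{The range of the parameters}

\subsection{Limits of waves}\label{S.lim}

\begin{lemma}\label{l.lim}
Let $h_n$ be a sequence of Stokes waves, or of solitary waves, with $\D_ph_n$ uniformly bounded. Suppose that their crest and trough speeds converge to $q_c$ and $q_t$, with $q_c<q_t$. Then a subsequence converges in $C^2_{\rm loc}(\Sigma)$ to a wave with these speeds. Along this subsequence, either $L_n$ has a finite limit and the limiting wave is a Stokes wave, or $L_n\to\infty$ and it is solitary.
\end{lemma}

\pf By Lemma~\ref{l.bounds}(a) the velocities are uniformly bounded. So $h_n$ is bounded in $C^1$, and $\D_ph_n$ is bounded away from zero. The local estimates for uniformly elliptic oblique problems, used in the same way in \cite{CS04,W13}, then bound $h_n$ in $C^{3,\alpha}(\Sigma)$. Passing to a subsequence, we have $h_n\to h$ in $C^2_{\rm loc}$ and $L_n\to L\le\infty$. Here $L>0$, since the slopes are bounded and $q_c<q_t$. If $L<\infty$, then $h$ is a Stokes wave by (MP).

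Suppose $L=\infty$. Then $h$ is even and is nonincreasing for $x>0$. Let $\hat h$ be a subsequential limit of $h_n(L_n+\cdot\,,\cdot)$, or of the upstream states if the $h_n$ are solitary. It is even and is nondecreasing for $x>0$, and its surface speed at $x=0$ is $q_t$. Being monotone, $h$ and $\hat h$ converge to streams as $x\to\infty$. These streams have the same $R$ and $\SF$, so they coincide by \eqref{e.conj}. By Theorem~\ref{t.klw}, $\hat h$ cannot be a solitary wave, so it is the stream $H(\cdot\,;q_t)$. Therefore $h$ converges to $H(\cdot\,;q_t)$. Its crest speed is $q_c<q_t$, so it is a solitary wave.
\done

We can now finish the proof of Theorem~\ref{t.smooth}(i). Let $q_n\in I$ tend to an endpoint $q\ne s_*$ of a component of $I$, and suppose that $\inf u$ stays bounded away from zero. By Lemma~\ref{l.bounds}(a), $\sigma(q_n)$ is bounded. Its limit points are at least $s_*$, and $s_*>q$. Lemma~\ref{l.lim} then gives $q\in I$, which is impossible because $I$ is open.

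\subsection{Proof of Theorem~\ref{t.class}}

Let $\omega\ge0$, and put $W=\{(q_c,q_t):0<q_c<q_t\}$. By Lemma~\ref{l.bounds}(b), every wave satisfies
\begin{equation}\label{e.height}
q_t^2\le q_c^2+2/q_c ,
\end{equation}
and $h_p$ is bounded as long as $q_c$ stays in a compact subset of $(0,\infty)$. So Lemma~\ref{l.lim} applies whenever the speeds converge to a point of $W$. In particular, the boundary of $\UU$ in $W$ is contained in the graph $\Lambda=\{(q,\sigma(q)):q\in I\}$.

The set $\UU$ is not empty, since Stokes waves of small amplitude bifurcate from subcritical streams \cite{CS04,KK14}. By \eqref{e.height}, $\UU\ne W$. As $W$ is connected, $\UU$ has a boundary point in $W$, and therefore $I\ne\emptyset$. By Theorem~\ref{t.smooth}(i) and the bound on $h_p$, the only possible endpoints of a component of $I$ are $0$ and $s_*$. Hence $I=(0,s_*)$. If $\sigma(q)$ had a limit point greater than $s_*$ as $q\to s_*$, Lemma~\ref{l.lim} would give a solitary wave with crest speed $s_*$. So $\sigma(q)\to s_*$.

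It follows that $W\setminus\Lambda$ has two components. One is the set $W_-$ described in the theorem. The other, $W_+$, lies above $\Lambda$ and above the part $q_c\ge s_*$ of the diagonal. Each of them is either contained in $\UU$ or disjoint from it. By \eqref{e.height}, $W_+$ is disjoint from $\UU$. So is $\Lambda$, because $\UU$ is open and $\Lambda\subset\overline{W_+}$. Hence $\UU=W_-$.

Finally, let $q_t\uparrow\sigma(q_c)$. The limit given by Lemma~\ref{l.lim} cannot be a Stokes wave, since $\Lambda\cap\UU=\emptyset$. So $L\to\infty$, and by Theorem~\ref{t.main} the limit is $h^{q_c}$.
\done

\section{Overhanging waves}

In this section we prove Theorem~\ref{t.over}. The scheme is that of Proposition~\ref{p.cap}, but we work in the physical plane, and analyticity takes the place of Lemma~\ref{l.small}.

Suppose there are two distinct waves, labeled $j=1,2$. By \eqref{e.up} and monotonicity in $x$, $\varphi_j>0$ in $G_j$. Extend each $\varphi_j$ by zero, and put $d=\varphi_1-\varphi_2$. This function is continuous for $y\ge0$ and harmonic in $G_1\cap G_2$. Nodal domains are now taken in the quadrant $x\ge0$, $y\ge0$. A positive one lies in $G_1$, and a negative one in $G_2$, apart from points of the bed.

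\medskip
1. (Behavior at the crest) Near the common crest $(0,b)$, each $S_j$ is analytic and each $\varphi_j$ continues analytically across it \cite{KiNi}. The difference of the continuations is harmonic and even. It vanishes at the crest together with its gradient, because the two crest speeds agree. It is not identically zero; otherwise $\varphi_1=\varphi_2$ on the connected set $G_1\cap G_2$, and the waves would coincide. Its leading term is therefore a harmonic polynomial of degree at least two, which takes both signs in the lower half-plane. Hence $d$ takes both signs in $G_1\cap G_2$ arbitrarily near the crest.

Moreover, $d(0,\cdot)$ is analytic on $(0,b]$. It is not identically zero, since $d_x=0$ on the axis. So it has finitely many zeros in any interval $[a,b]$ with $a>0$.

\medskip
2. (Sliding) We claim that a bounded nodal domain $D$ whose closure misses the bed meets the axis $x=0$. Suppose it does not, and say $d>0$ in $D$. For $(x,y)\in D$, let $x'$ be the left endpoint of the maximal horizontal segment in $D$ through this point. Then
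\[
\varphi_2(x,y)<\varphi_1(x,y)<\varphi_1(x',y)=\varphi_2(x',y).
\]
So there is a unique $r\in(0,x-x')$ with $\varphi_2(x-r,y)=\varphi_1(x,y)$. By passing to limits, for each $(x,y)\in\bar D$ there is an $r\in[0,x]$ that satisfies this equation and has $(x-r,y)\in\bar G_2$. It is unique by monotonicity, and hence continuous on $\bar D$. It vanishes at the left endpoints $(x',y)$.

Let $r$ attain its maximum $r_*>0$ at $z=(x,y)$. Then either $z\in D$ or $z\in S_1\setminus\bar G_2$. In both cases all points of $G_1$ near $z$ lie in $D$. Also $x>r_*$. This is clear if $z\in D$; in the other case $y<b$ and $x-r_*=X_2(y)>0$. So near $z$ the translate $G_2+r_*e_1$ contains $G_1$, and the function
\[
\varphi_2(\cdot-r_*,\cdot)-\varphi_1
\]
is harmonic and nonnegative in $G_1$. It vanishes at $z$. If $z\in S_1$, the two surfaces are tangent at $z$, and the two gradients there have the same length $\sqrt{2(R-y)}$, so they are equal. By the strong maximum principle or Hopf's lemma, the function vanishes near $z$. Thus $\{r=r_*\}$ is open and closed in $\bar D$, which contradicts the vanishing of $r$ at the left endpoints.

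\medskip
3. (Absence of caps) Call a {\it cap} a simple arc from the axis to $S_2$ on which $d>0$, or from the axis to $S_1$ on which $d<0$. We require it to lie, apart from its endpoints, in $G_2\cap\{x>0\}$ or in $G_1\cap\{x>0\}$ respectively.

A nodal domain $D$ as in step 2 contains a cap. To see this, note that $D$ meets the axis. It is not contained in $G_1\cap G_2$, for otherwise $d$ would be harmonic in the union of $D$ and its mirror image, and zero on the boundary of that set. So a path in $D$ leads from the axis to the free surface of the other wave.

Suppose a cap exists, say a positive one starting at $(0,a)$. It cuts off from $G_2\cap\{x\ge0\}$ a bounded region that stays away from the bed and contains all the points of that set near the crest. By step 1, a negative nodal domain meets this region. It lies in $G_2$ and cannot cross the cap, so it is contained in the region. It therefore contains a negative cap that starts on the axis above $(0,a)$. Repeating the argument, with the roles of the waves exchanged each time, we find infinitely many sign changes of $d(0,\cdot)$ in $[a,b]$. This contradicts step 1. So there are no caps.

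\medskip
4. (Conclusion) For fixed $R$, the flux $\varphi^\infty(0)=s\delta+\omega\delta^2/2$ has derivative $s+\omega\delta-\delta/s$ with respect to $\delta$. This derivative is concave on $[0,R)$ and positive at $\delta=0$, and by \eqref{e.up} it is positive exactly for supercritical streams. So the supercritical depths form an interval on which the flux increases. We may assume $\delta_1\ge\delta_2$.

If $\delta_1>\delta_2$, then $\varphi_1^\infty-\varphi_2^\infty$ is affine on $[0,\delta_2]$ and positive at both ends, so it is positive on $[0,\delta_1)$. Hence $d>0$ on the bed, and $d\ge0$ for large $x$. A negative nodal domain exists by step 1. It is bounded and stays away from the bed, so it contains a cap.

If $\delta_1=\delta_2$, then $d$ vanishes on the bed and tends to zero at infinity. Take a point on the axis where $|d|=2\epsilon>0$. The component of $\{|d|>\epsilon\}$ that contains it is bounded and stays away from the bed. By the maximum principle it is not contained in $G_1\cap G_2$, so it contains a cap.

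Both cases contradict step 3.
\done

\appendix

\section{Bounds on the velocity}

The following estimates use maximum principles for the speed and the pressure, of the kind applied to water waves in \cite{CS04,Va08}.

\begin{lemma}\label{l.bounds}
Let $h$ be a Stokes wave or a solitary wave.
\begin{itemize}
\item[(a)] $|\nabla\psi|^2\le q_t^2+2\Omega(1)-2\min\Omega$, and $q_t^2\le q_c^2+2\sup h_p$.
\item[(b)] If $\omega\ge0$, then $q_t^2\le q_c^2+2/q_c$, and $h_p\le q_c^{-1}(1+q_t^2/q_c^2)^{1/2}$.
\end{itemize}
\end{lemma}

\pf 1. Let $\Phi=\half|\nabla\psi|^2+\Omega(\psi)$, and let $M$ be the sum of the Hessian of $\psi$ and $\omega(\psi)$ times the identity. From \eqref{e.psi} we have $\nabla\Phi=M\nabla\psi$, $\operatorname{tr}M=\omega$ and $\Delta\Phi=-2\det M$. The Cayley--Hamilton theorem then gives
\begin{equation}\label{e.Phi}
|\nabla\psi|^2\Delta\Phi=2|\nabla\Phi|^2-2\omega\,\nabla\psi\cdot\nabla\Phi .
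\end{equation}
On the bed $\Phi_y=0$. For a solitary wave, $\Phi\to\half q_t^2+\Omega(1)$ at infinity. By the maximum principle and Hopf's lemma, $\Phi$ lies between the bounds of its surface values:
\begin{equation}\label{e.speed}
q_c^2\le|\nabla\psi|^2+2\Omega(\psi)-2\Omega(1)\le q_t^2 .
\end{equation}
The wave height $\half(q_t^2-q_c^2)$ is at most the depth under the crest, which is $\int_0^1h_p(0,p)\,dp$. This proves (a).

2. Let $\omega\ge0$. Then \eqref{e.speed} gives $|\nabla\psi|\ge q_c$. Under the crest $h_p=1/|\nabla\psi|\le1/q_c$, and the first claim in (b) follows.

The pressure is $P=\Omega(1)-\Phi-y$. At an interior critical point of $P$, \eqref{e.Phi} gives $|\nabla\psi|^2\Delta P=-2-2\omega u<0$, so the point is not a minimum. On the bed $P_y=-1$. On the surface $P=0$, and for a solitary wave the limit of $P$ at infinity is hydrostatic. Hence $P\ge0$ in the fluid, and $P_y\le0$ on the surface. For $0<x<L$, the horizontal momentum equation now gives
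\[
u\,\frac{d}{dx}\,u(x,\eta(x))=-P_x=\eta'P_y\ge0 .
\]
So $u\ge q_c$ on the surface, and $|h_x|=|v|/u\le q_t/q_c$ there. The function $h_x$ is a variation that vanishes on the bed, and is periodic or tends to zero at infinity. By the maximum principle the same bound holds throughout $\Sigma$. The second claim follows from $h_p=(1+h_x^2)^{1/2}/|\nabla\psi|$.
\done

\begin{thebibliography}{99}

\bibitem{AT81a}
{\sc C.~J. Amick and J.~F. Toland}, {\em On solitary water-waves of finite amplitude}, Arch. Rational Mech. Anal., 76 (1981), pp.~9--95.

\bibitem{AT81b}
{\sc C.~J. Amick and J.~F. Toland}, {\em On periodic water-waves and their convergence to solitary waves in the long-wave limit}, Philos. Trans. Roy. Soc. London Ser. A, 303 (1981), pp.~633--669.

\bibitem{BN91}
{\sc H.~Berestycki and L.~Nirenberg}, {\em On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat., 22 (1991), pp.~1--37.

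\bibitem{CS04}
{\sc A.~Constantin and W.~Strauss}, {\em Exact steady periodic water waves with vorticity}, Comm. Pure Appl. Math., 57 (2004), pp.~481--527.

\bibitem{CrSt}
{\sc W.~Craig and P.~Sternberg}, {\em Symmetry of solitary waves}, Comm. Partial Differential Equations, 13 (1988), pp.~603--633.

\bibitem{DPMW}
{\sc J.~D\'avila, M.~del Pino, M.~Musso, and M.~H. Wheeler}, {\em Overhanging solitary water waves}, arXiv:2409.01182.

\bibitem{FL13}
{\sc R.~L. Frank and E.~Lenzmann}, {\em Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math., 210 (2013), pp.~261--318.

\bibitem{FLS16}
{\sc R.~L. Frank, E.~Lenzmann, and L.~Silvestre}, {\em Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math., 69 (2016), pp.~1671--1726.

\bibitem{HW53}
{\sc P.~Hartman and A.~Wintner}, {\em On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math., 75 (1953), pp.~449--476.

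\bibitem{Survey}
{\sc S.~V. Haziot, V.~M. Hur, W.~A. Strauss, J.~F. Toland, E.~Wahl\'en, S.~Walsh, and M.~H. Wheeler}, {\em Traveling water waves---the ebb and flow of two centuries}, Quart. Appl. Math., 80 (2022), pp.~317--401.

\bibitem{HW23}
{\sc S.~V. Haziot and M.~H. Wheeler}, {\em Large-amplitude steady solitary water waves with constant vorticity}, Arch. Ration. Mech. Anal., 247 (2023); arXiv:2110.04901.

\bibitem{KN78}
{\sc G.~Keady and J.~Norbury}, {\em On the existence theory for irrotational water waves}, Math. Proc. Cambridge Philos. Soc., 83 (1978), pp.~137--157.

\bibitem{KiNi}
{\sc D.~Kinderlehrer and L.~Nirenberg}, {\em Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4), 4 (1977), pp.~373--391.

\bibitem{Ko04}
{\sc K.~Kobayashi}, {\em Numerical verification of the global uniqueness of a positive solution for Nekrasov's equation}, Japan J. Indust. Appl. Math., 21 (2004), pp.~181--218.

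\bibitem{Ko10}
{\sc K.~Kobayashi}, {\em On the global uniqueness of Stokes' wave of extreme form}, IMA J. Appl. Math., 75 (2010), pp.~647--675.

\bibitem{K23}
{\sc V.~Kozlov}, {\em On the first bifurcation of solitary waves}, arXiv:2311.15336.

\bibitem{K24}
{\sc V.~Kozlov}, {\em On non-uniqueness of solitary waves on two-dimensional rotational flow}, arXiv:2404.00664.

\bibitem{KK14}
{\sc V.~Kozlov and N.~Kuznetsov}, {\em Dispersion equation for water waves with vorticity and Stokes waves on flows with counter-currents}, Arch. Ration. Mech. Anal., 214 (2014), pp.~971--1018.

\bibitem{KKL17}
{\sc V.~Kozlov, N.~Kuznetsov, and E.~Lokharu}, {\em On the Benjamin--Lighthill conjecture for water waves with vorticity}, J. Fluid Mech., 825 (2017), pp.~961--1001.

\bibitem{KKM04}
{\sc V.~Kozlov, N.~Kuznetsov, and O.~Motygin}, {\em On the two-dimensional sloshing problem}, Proc. R. Soc. Lond. Ser. A, 460 (2004), pp.~2587--2603.

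\bibitem{KL23}
{\sc V.~Kozlov and E.~Lokharu}, {\em Global bifurcation and highest waves on water of finite depth}, Arch. Ration. Mech. Anal., 247 (2023); arXiv:2010.14156.

\bibitem{KLW}
{\sc V.~Kozlov, E.~Lokharu, and M.~H. Wheeler}, {\em Nonexistence of subcritical solitary waves}, Arch. Ration. Mech. Anal., 241 (2021), pp.~535--552.

\bibitem{Lin}
{\sc Z.~Lin}, {\em On linear instability of 2D solitary water waves}, Int. Math. Res. Not. IMRN, (2009), pp.~1247--1303.

\bibitem{PS}
{\sc R.~L. Pego and S.-M. Sun}, {\em Asymptotic linear stability of solitary water waves}, Arch. Ration. Mech. Anal., 222 (2016), pp.~1161--1216; arXiv:1009.0494.

\bibitem{Pl92}
{\sc P.~I. Plotnikov}, {\em Nonuniqueness of solutions of the problem of solitary waves and bifurcation of critical points of smooth functionals}, Math. USSR-Izv., 38 (1992), pp.~333--357.

\bibitem{Russell}
{\sc J.~S. Russell}, {\em Report on waves}, in Report of the 14th Meeting of the British Association for the Advancement of Science, John Murray, London, 1844, pp.~311--390.

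\bibitem{Va08}
{\sc E.~Varvaruca}, {\em On some properties of traveling water waves with vorticity}, SIAM J. Math. Anal., 39 (2008), pp.~1686--1692.

\bibitem{W13}
{\sc M.~H. Wheeler}, {\em Large-amplitude solitary water waves with vorticity}, SIAM J. Math. Anal., 45 (2013), pp.~2937--2994.

\end{thebibliography}

\end{document}
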